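\documentclass[reqno,english]{amsart}
\usepackage{amsmath,amssymb,amsthm,float}
\usepackage[hmargin=2.5cm,vmargin=2.5cm]{geometry}
\usepackage[colorlinks=true]{hyperref}
\allowdisplaybreaks

\newcommand{\R}{\mathbb R}
\newcommand{\pp}{\partial}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\Err}{\mathrm{Err}}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Global solutions with scale-invariant tails]{Classification of long-time dynamics for the energy critical heat equation with scale-invariant tails}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
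We classify the positive global solutions of
\[
\pp_tu=\Delta u+u^{\frac{n+2}{n-2}}\quad\mbox{in }\R^n\times(0,\infty),\qquad n\ge3,
\]
whose initial values satisfy $|x|^{\frac{n-2}2}u_0(x)\to A>0$ with a Dini rate. These data have infinite energy and lie at the endpoint left out of the Fila--King conjecture. No symmetry, smallness or a priori bound is assumed. Each solution is asymptotic either to one forward self-similar solution $\Theta$, or to the sum of $\Theta$ and exactly one Aubin--Talenti bubble. The bubble never appears for $n=3,4,5$. Its scale is $t^{\frac54\Theta(0,1)+o(1)}$ for $n=6$, and it converges for $n\ge7$. For global threshold solutions in $\R^6$ we find the exact amplitude $A$ at which the decay changes from a continuum of anomalous rates to the self-similar rate.
\end{abstract}

\maketitle

\section{Introduction and main results}

We study the Cauchy problem
\begin{equation}\label{heat}
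\begin{cases}
\pp_tu=\Delta u+u^p&\mbox{in }\R^n\times(0,\infty),\\
u(\cdot,0)=u_0\ge0&\mbox{in }\R^n,
\end{cases}
\qquad n\ge3,\quad p=\frac{n+2}{n-2},\quad m:=\frac{n-2}2 .
\end{equation}
This is the equation of Fujita \cite{Fujita} with the Sobolev exponent. The scaling $u\mapsto c^mu(cx,c^2t)$ preserves both the equation and the integral of the energy density
\[
e(u)=\tfrac12|\nabla u|^2-\tfrac1{p+1}u^{p+1}.
\]
By \cite{CGS}, the positive steady states are the Aubin--Talenti bubbles
\[
U_{\mu,\xi}(x)=\alpha_n\Big(\frac{\mu}{\mu^2+|x-\xi|^2}\Big)^m,\qquad \alpha_n=[n(n-2)]^{m/2},\qquad U:=U_{1,0}.
\]

A basic problem is to determine what a global solution can do as $t\to\infty$. The answer depends on the tail $u_0\approx A|x|^{-\gamma}$, and the most delicate solutions are those on the border of blow-up. We call a global solution \emph{subthreshold} if the solution starting from $(1+\eps)u_0$ is global for some $\eps>0$. Otherwise we call it a \emph{threshold} solution.

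For $\gamma<m$ there are no global solutions \cite{LeeNi}. For $\gamma>m$, Fila and King \cite{FK} conjectured a table of rates for radial threshold solutions. Solutions with such rates were constructed by del Pino, Musso and Wei \cite{DMW} for $n=3$, by Wei, Zhang and Zhou \cite{WZZ} for $n=4$, and by Li, Wei, Zhang and Zhou \cite{LWZZ} for $n=5$. The last paper is our starting point. In all of these works a bubble is driven by the \emph{linear} heat flow of the tail. In the energy space there are also resolution and classification theorems, due to Aryan \cite{Aryan}, Kim and Merle \cite{KM1,KM2}, and Jeong and Kim \cite{JK}.

The remaining power $\gamma=m$ behaves differently. The tail is invariant under scaling, its energy is infinite, and its evolution stays nonlinear forever. The model solutions are the forward self-similar solutions
\[
\Theta(x,t)=t^{-m/2}\theta(x/\sqrt t),
\]
where the profile $\theta$ belongs to the set $\mathcal S_A$ of smooth positive solutions of
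\begin{equation}\label{profile}
\Delta\theta+\tfrac12y\cdot\nabla\theta+\tfrac m2\theta+\theta^p=0\ \mbox{ in }\R^n,\qquad \lim_{|y|\to\infty}|y|^m\theta(y)=A .
\end{equation}
These profiles were studied in \cite{HW,EK,SW,Naito08}. Let $\theta_\alpha$ be the radial solution of the equation in \eqref{profile} with $\theta_\alpha(0)=\alpha>0$, and put
\[
\Lambda(\alpha)=\lim_{r\to\infty}r^m\theta_\alpha(r),\qquad A^*=\sup_{\alpha>0}\Lambda(\alpha)<\infty .
\]
The set $\mathcal S_A$ is empty for $A>A^*$. For $0<A<A^*$ it is nonempty and has a minimal element $\underline\theta_A$. Naito \cite{Naito08} proved that there is a second profile if $n\le5$, and that the radial profile is unique if $n\ge6$ and $A$ is small.

Less is known about the dynamics. Small solutions are asymptotically self-similar \cite{CW}. Threshold and subthreshold solutions with such tails were investigated by Pol\'a\v cik and Quittner \cite{PQ}, Quittner \cite{Q17} and Naito \cite{Naito20}. Recently Hisa, Takahashi and Zhanpeisov \cite{HTZ} glued a bubble to a forward self-similar solution in $\R^6$ and obtained nonnegative solutions that decay more slowly than $t^{-1}$. Their work is the closest to ours. It raises the question of which combinations of bubbles and self-similar solutions can occur, and in which dimensions. We answer this question for all $n\ge3$ and without symmetry. The outcome for threshold solutions is shown in Table~\ref{tab}.

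\begin{table}[H]
\centering
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|c|c|c|c|}
\hline
&amplitude&asymptotic state&$\|u(\cdot,t)\|_{L^\infty}$\\ \hline
$n=3,4,5$&$0<A<A^*$&non-minimal $\Theta$&$t^{-(n-2)/4}$\\ \hline
$n=6$&$A=\Lambda(\alpha)$, $0<\alpha\le\frac25$&minimal $\Theta$ and a spreading bubble&$t^{-\frac52\alpha+o(1)}$\\ \hline
$n=6$&$\Lambda(\frac25)<A<A^*$&non-minimal $\Theta$&$t^{-1}$\\ \hline
$n\ge7$&$A$ small&minimal $\Theta$ and a fixed bubble&$1$\\ \hline
\end{tabular}
\medskip
\caption{Global threshold solutions for $\gamma=\frac{n-2}2$.}\label{tab}
\end{table}

\noindent\textbf{Notations:}
\begin{itemize}
\item $a\lesssim b$ means $a\le Cb$, and $a\sim b$ means $a\lesssim b\lesssim a$. Constants may depend on the solution, but not on time. The symbol $o(1)$ refers to $t\to\infty$, or to $k\to\infty$ along a sequence.
\item $\jb x=\sqrt{1+|x|^2}$, $B_r=B_r(0)$, and $Q_r(x,t)=B_r(x)\times(t-r^2,t]$.
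\item $\eta$ is a fixed smooth, radially nonincreasing function with $\1_{B_1}\le\eta\le\1_{B_2}$.
\end{itemize}

We assume that, for some $A>0$ and some nonincreasing function $\omega$,
\begin{equation}\label{data}
0\le u_0\in L^\infty(\R^n),\qquad \big||x|^mu_0(x)-A\big|\le\omega(|x|)\ \mbox{ for }|x|\ge1,\qquad\int_1^\infty\frac{\omega(r)}r\,dr<\infty .
\end{equation}

\begin{theorem}\label{main}
Let $n\ge3$, and let $u$ be a global classical solution of \eqref{heat}, bounded on bounded time intervals, with $u_0$ satisfying \eqref{data}. Then there is a profile $\theta\in\mathcal S_A$ such that one of the following holds as $t\to\infty$, uniformly in $x\in\R^n$.
\begin{itemize}
\item[(I)] $u(x,t)=(1+o(1))\,\Theta(x,t)$.
\item[(II)] $n\ge6$, and there are $\mu(t)>0$, $\xi(t)\in\R^n$ with $\mu+|\xi|=o(\sqrt t)$ such that
\begin{equation}\label{resolution}
u(x,t)=(1+o(1))\big(\Theta(x,t)+U_{\mu(t),\xi(t)}(x)\big).
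\end{equation}
If $n=6$, then $\theta(0)\le\frac25$, $\xi=o(\mu)$, and
\begin{equation}\label{rate6}
\lim_{t\to\infty}\frac{\mu(ct)}{\mu(t)}=c^{\frac54\theta(0)}\ \mbox{ for all }c>0,\qquad\|u(\cdot,t)\|_{L^\infty}=t^{-\frac52\theta(0)+o(1)} .
\end{equation}
If $n\ge7$, then $\mu(t)$ and $\xi(t)$ have finite limits, and the limit of $\mu$ is positive.
\end{itemize}
\end{theorem}

The second theorem decides between the two alternatives.

\begin{theorem}\label{threshold}
Let $u$ be as in Theorem \ref{main}, with $A<A^*$. Then $u$ is subthreshold if and only if {\rm(I)} holds with $\theta=\underline\theta_A$. If $u$ is a threshold solution, then:
\begin{itemize}
\item[(a)] For $n=3,4,5$, alternative {\rm(I)} holds with $\theta\ne\underline\theta_A$.
\item[(b)] For $n=6$, the function $\Lambda$ maps $(0,\frac25]$ increasingly onto an interval $(0,A_c]$ with $A_c<A^*$. If $A=\Lambda(\alpha)$ with $\alpha\le\frac25$, then {\rm(II)} holds with $\theta=\theta_\alpha$. If $A>A_c$, then {\rm(I)} holds with $\theta\ne\underline\theta_A$.
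\item[(c)] For $n\ge7$ and $A$ below a constant depending only on $n$, alternative {\rm(II)} holds with $\theta=\underline\theta_A$.
\end{itemize}
\end{theorem}

\begin{remark}\leavevmode
\begin{itemize}
\item The amplitude $A$ and the core of $u_0$ may be large. Bubble towers, clusters of bubbles, infinite time blow-up and oscillation between profiles are all excluded.
\item The rates $t^{-3(2-\gamma)/2}$ found in \cite{LWZZ} for $n=5$ approach $t^{-3/4}$ as $\gamma\downarrow\frac32$. By Theorem \ref{main}, at $\gamma=\frac32$ the bubble disappears and there is no logarithmic correction.
\item Condition \eqref{data} allows $\omega(r)=C(1+\ln r)^{-1-\eps}$. It is slightly stronger than convergence of $|x|^mu_0$, and we do not know whether convergence alone suffices. The range $\gamma>m$ is not treated here.
\item Global existence is a hypothesis in both theorems. For continuous, radially nonincreasing data, the solution on the border of blow-up is known to be global; see \cite{GV} and \cite[Table 1]{Q17}.
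\end{itemize}
\end{remark}

In $\R^6$, every power between the stationary rate and the self-similar rate is attained.

\begin{corollary}\label{cor}
For $n=6$ and each $k\in(0,1)$, there is a positive global solution of \eqref{heat} with $\|u(\cdot,t)\|_{L^\infty}=t^{-k+o(1)}$.
\end{corollary}

The proof does not use a multi-bubble ansatz. A relative energy gives convergence to $\Theta$ outside a region $|x|=o(\sqrt t)$. For $n\le4$ we exclude concentration in that region by identities of Obata type \cite{Obata,GS,BV}. For $n\ge5$ we follow only two scales: the size $\mu$ of the highest bubble and the radius $\lambda$ of the whole cluster. By convexity of $u^p$, the background and all other bubbles push $\mu$ upward. This favorable sign underlies the work of Wang and Wei \cite{WW} on finite time blow-up, and we control the errors by the dissipation, as in \cite{KM1}. In the other direction, we bound $\lambda$ by the corrected second moment that Miura, Takahashi and Zhou \cite{MTZ} introduced for finite time blow-up, following Waldron \cite{Waldron}. In $\R^6$ the two estimates hold with the same constant. This forces $\lambda\sim\mu$ and gives the exponent in \eqref{rate6}.

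Sections \ref{sec-energy}--\ref{sec-final} contain the proofs. Two auxiliary lemmas are proved in the appendices.

\section{Approximate solution and the relative energy}\label{sec-energy}

From now on $u$ is as in Theorem \ref{main}, and all times are large. In the variables $y=x/\sqrt t$, $s=\ln t$, the function $w=t^{m/2}u$ solves
\[
w_s=-\mathcal Lw+w^p,\qquad\mathcal L:=-\Delta-\tfrac12y\cdot\nabla-\tfrac m2 .
\]
We first remove the tail, and record what we need about profiles.

\begin{lemma}\label{lem-V}
Let $\chi(y)=1-\eta(y/R_0)$ with $R_0$ large. There are a solution $V$ of $V_s=-\mathcal LV+\chi V^p$, a function $V_*(y)$ with $|y|^mV_*\to A$ at infinity, and a nonincreasing integrable function $\epsilon(s)$, such that
\[
V\sim\jb y^{-m},\qquad|\nabla V|\lesssim1,\qquad|V-V_*|+|\nabla(V-V_*)|+\jb y^{-1}|V_s|\lesssim\epsilon(s)\jb y^{-m}.
\]
The difference $v:=w-V$ is nonnegative, and $v,\nabla v,\nabla^2v,v_s$ are $O(e^{-|y|^2/6})$ locally uniformly in $s$.
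\end{lemma}

\begin{lemma}\label{lem-profile}
Every element of $\mathcal S_A$ is radial, and $\mathcal S_A$ is at most countable. If $n=6$, then $\Lambda$ is continuous and increasing on $(0,\frac25]$, $\Lambda(0+)=0$, and $\Lambda(\alpha)>\Lambda(\frac25)$ for $\alpha>\frac25$.
\end{lemma}

The proofs are in Appendices \ref{app-V} and \ref{app-profile}.

Let $\rho=e^{|y|^2/4}$, and let $(\cdot,\cdot)$ and $\|\cdot\|$ refer to $L^2(\rho\,dy)$. By \cite{EK},
\[
(\mathcal Lv,v)\sim\int(|\nabla v|^2+\jb y^2v^2)\rho ,
\]
and the corresponding space embeds compactly in $L^2(\rho\,dy)$. We have $v_s=-\mathcal Lv+g$, where $g=\pp_vG$ and
\[
g=(V+v)^p-\chi V^p,\qquad G=\frac{(V+v)^{p+1}-V^{p+1}}{p+1}-\chi V^pv .
\]
Define
\[
\mathcal E(s)=\frac12(\mathcal Lv,v)-\int G\rho,\qquad D(s)=\|v_s\|^2,\qquad X(s)=(\mathcal Lv,v)+\int v^{p+1}\rho .
\]

\begin{proposition}\label{prop-energy}
We have $\int^\infty D\,ds<\infty$ and $X\lesssim1+D$, and $\mathcal E(s)$ has a finite limit.
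\end{proposition}

\begin{proof}
Where $\chi=1$, Lemma \ref{lem-V} gives
\[
|V_s\,\pp_VG|\lesssim\epsilon\jb y\big(V^{p-1}v^2+Vv^p\1_{v\ge V}\big)\lesssim\epsilon\big(\jb y^2v^2+v^{p+1}\big).
\]
For $p\le2$ the last step is immediate. For $2<p\le5$ it follows from $av^p\le v^{p+1}+a^{p-1}v^2$ with $a=\jb yV$. On $B_{2R_0}$ there is an additional term $O(\epsilon v)$. Hence
\begin{equation}\label{E'}
|\mathcal E'+D|\lesssim\epsilon(1+X).
\end{equation}
Fix $q\in(2,p+1)$. Separating the cases $v\ge CV$ and $v\le CV$, we find for any $\eps>0$ that
\[
vg-qG\ge cv^{p+1}-\eps v^2-C_\eps\1_{|y|\le C_\eps}.
\]
Thus $P=\|v\|^2$ satisfies
\begin{equation}\label{P'}
\sqrt{PD}\ge\tfrac12P'=-q\mathcal E+\big(\tfrac q2-1\big)(\mathcal Lv,v)+\int(vg-qG)\rho\ge-q\mathcal E+cX-C .
\end{equation}
Since $P\lesssim X$, we get $X\lesssim1+\mathcal E_++D$. By \eqref{E'} and Gronwall's inequality, $\mathcal E$ is bounded above. Therefore $X\lesssim1+D$ and $\mathcal E(s)\le C-\int_{s_0}^s(1-C\epsilon)D$.

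Suppose that $\int^\infty D=\infty$. We use the concavity argument of \cite{Levine}. By \eqref{P'} there is $\delta>0$ with $P'\ge4(1+2\delta)\int_{s_0}^sD$ for large $s$, so $P\to\infty$. The function $Q=\int_{s_0}^sP$ satisfies $(P-P(s_0))^2\le4Q\int_{s_0}^sD$. Hence $QQ''\ge(1+\delta)Q'^2$ for large $s$. Then $Q^{-\delta}$ is positive, concave and tends to zero, which is impossible. So $D$ is integrable, and by \eqref{E'} so is $\mathcal E'$.
\end{proof}

We have $t^{1+m/2}u_t=v_s+V_s-\frac12(y\cdot\nabla w+mw)$ and $\int_{B_r}w^2\lesssim r^2\|w\|_{H^1(B_1)}^2$. It follows that
\begin{equation}\label{diss}
t\int_{B_{r\sqrt t}}u_t^2\,dx\lesssim D(\ln t)+r^2\qquad\mbox{for }0<r\le1 .
\end{equation}

The next lemma is the usual $\eps$-regularity theorem \cite{CDZ,MTZ}. We give the argument because the constants must not depend on time.

\begin{lemma}\label{lem-eps}
For large $t$, all $x\in\R^n$ and $r\le\sqrt t/2$,
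\begin{equation}\label{morrey}
\int_{B_r(x)}u(\cdot,t)^2+\iint_{Q_r(x,t)}(|\nabla u|^2+u^{p+1})\lesssim r^2 .
\end{equation}
For each $\delta>0$ there is $\eps>0$ such that $\iint_{Q_r(x,t)}u^{p+1}\le\eps r^2$ implies $r^mu(x,t)\le\delta$.
\end{lemma}

\begin{proof}
Let $\mathcal G=e^{-|x-x_0|^2/(4(T-t))}$ and $\mathcal F_{x_0,T}(t)=\int\big(e(u)+\frac{mu^2}{4(T-t)}\big)\mathcal G\,dx$. By \cite{GK} and \cite[Proposition 23.8]{QS}, $\mathcal F$ is nonnegative and nonincreasing for $t<T$, and
\begin{equation}\label{GK}
\frac1{T-t}\int u^2\mathcal G\lesssim\mathcal F(t)^{\frac2{p+1}},\qquad\frac1{T-t}\int_t^{\frac{t+T}2}\!\!\int(|\nabla u|^2+u^{p+1})\mathcal G\lesssim\mathcal F(t)+\mathcal F(t)^{\frac2{p+1}} .
\end{equation}
There is $t'\in[t/4,t/2]$ with $X(\ln t')\lesssim1$. Then $\mathcal F_{x_0,T}(t')\lesssim1$ for all $x_0$ and all $T\in[t,2t]$. Taking $T=t+r^2$ gives \eqref{morrey}.

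For the second claim we rescale. It suffices to consider solutions $u_k$ that satisfy \eqref{morrey} and $\iint_{Q_1}u_k^{p+1}\to0$, where $Q_1=Q_1(0,0)$, and to show that $u_k(0,0)\to0$. Caccioppoli's inequality gives $\iint_{Q_{1/2}}(|\nabla u_k|^2+u_k^2)\to0$. Let $h$ be small, $|x_0|\le h$ and $|T|\le h^2$. Averaging $\mathcal F$ over $[-3h^2,-2h^2]$ and using \eqref{morrey} outside $B_{1/2}$, we obtain
\[
\mathcal F_{x_0,T}(-2h^2)\le o(1)+Ce^{-c/h^2}.
\]
Let $(x_0,t_0)$ maximize $d^mu_k$ on $\overline{Q_h}$, where $d=h-\max\{|x|,|t|^{1/2}\}$, and put $\tau=u_k(x_0,t_0)^{-1/m}$. If $\tau\le d(x_0,t_0)/2$, then $u_k\le2^m\tau^{-m}$ on $Q_\tau(x_0,t_0)$. The interior gradient estimate then gives $\int_{B_\tau(x_0)}u_k(\cdot,t_0)^2\gtrsim\tau^2$. For $h$ small and $k$ large, this contradicts \eqref{GK} with $T=t_0+\tau^2$. Hence $u_k$ is bounded on $Q_{h/2}$, and parabolic regularity gives $u_k(0,0)\to0$.
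\end{proof}

\section{Formal analysis of $\mu$}

This section explains the three regimes. Only the constants in \eqref{kn} and \eqref{six} are used later.

Let $Z=mU+x\cdot\nabla U$, and let $c_n|x|^{2-n}$ be the fundamental solution of $-\Delta$. For $n\ge5$ put
\begin{equation}\label{kn}
k_n=\frac{c_n}{m\alpha_n}\int Z^2=\frac{\int Z^2}{m\int U^p},\qquad b_1=\int\Big(U^2+\frac{|x|^2}nU^{p+1}\Big),\qquad b_2=\frac1n\int U^{p+1}.
\end{equation}
For $n=6$ we have $U=24(1+r^2)^{-2}$ and $Z=2U\frac{1-r^2}{1+r^2}$. From $\int_0^\infty r^5(1+r^2)^{-4}dr=\frac16$ and $\int_0^\infty r^7(1+r^2)^{-6}dr=\frac1{40}$ we get
\begin{equation}\label{six}
b_1=\int Z^2=\frac85\int U^2,\qquad k_6=\frac45 .
\end{equation}
Projecting the error of $\Theta+U_{\mu,0}$ on the scaling direction, as in \cite[Section 3]{LWZZ}, suggests
\[
k_n\mu^{1-m}\dot\mu\approx\theta(0)\,t^{-m/2}.
\]
For $n=5$ this is incompatible with $\mu=o(\sqrt t)$. For $n=6$ it gives the exponent $\frac54\theta(0)$. For $n\ge7$ the right side is integrable.

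\section{Convergence in the outer region}

We call a sequence $s_k\to\infty$ \emph{good} if $D(s_k)\to0$.

\begin{proposition}\label{prop-outer}
There is $\theta\in\mathcal S_A$ such that $w(\cdot,s)\to\theta$ in $C^\infty_{\rm loc}(\R^n\setminus\{0\})$ and $w/\theta\to1$ uniformly on $\{|y|\ge r\}$, for each $r>0$. Moreover,
\begin{equation}\label{lower}
w\ge(1-o(1))\,\theta\quad\mbox{uniformly in }\R^n .
\end{equation}
There is $b\ge0$ such that $w(\cdot,s_k)^{p+1}\rightharpoonup\theta^{p+1}+b\,\delta_0$ along every good sequence. If $b=0$, then {\rm(I)} holds. If $b>0$, then $\|w(\cdot,s)\|_{L^\infty}\to\infty$.
\end{proposition}

\begin{proof}
\emph{Step 1. Large $|y|$.} We have $\int_{s-1}^s\int v^{p+1}\rho\lesssim1$. By Lemma \ref{lem-eps} with $r=\sqrt t/2$, there is $R_1\ge2R_0$ such that $pw^{p-1}\le\frac14$ for $|y|\ge R_1$ and all large $s$. In this region $v_s\le-\mathcal Lv+\frac14v$. If $R_1$ is large, $|y|^{-m-1}$ is a supersolution of this inequality. Hence
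\begin{equation}\label{far}
0\le v\lesssim|y|^{-m-1}\qquad\mbox{for }|y|\ge R_1 .
\end{equation}

\emph{Step 2. The limit profile.} Along a good sequence $X$ is bounded and $w_s\to0$ in $L^2_{\rm loc}$. So a subsequence of $v(s_k)$ converges in $L^2(\rho\,dy)$ to $\theta-V_*$, where $\theta\in H^1_{\rm loc}$ is a weak solution of the equation in \eqref{profile}. By \cite{BK} it is smooth, and by \eqref{far} it belongs to $\mathcal S_A$.

For any sequence $s_k\to\infty$ there is a good sequence $s_k'\in[s_k,s_k+1]$, and $\|v(s_k)-v(s_k')\|\to0$. Thus the orbit of $v$ is precompact in $L^2(\rho\,dy)$, and its limit set is a connected subset of $\mathcal S_A-V_*$. This set is countable by Lemma \ref{lem-profile}, so the limit set is one point $\theta-V_*$.

\emph{Step 3. Location of the concentration.} Let $w_k=w(\cdot,s_k)$ with $s_k$ good. By \cite{Lions}, along a subsequence
\[
w_k^{p+1}\rightharpoonup\theta^{p+1}+\sum_ja_j\delta_{y_j},\qquad a_j>0 .
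\]
Testing the equation with cut-offs of $w_k$ shows that $|\nabla w_k|^2$ has the same defect measure. The Sobolev inequality then gives $a_j\gtrsim1$. So the atoms are isolated, and $w_k\to\theta$ strongly in $H^1_{\rm loc}$ away from them.

Let $\varphi$ be a cut-off equal to $1$ near $y_j$ and vanishing near the other atoms. Testing with $\rho\varphi\,\pp_iw_k$ gives
\[
\int\pp_i(\rho\varphi)\Big(e(w_k)-\frac m4w_k^2\Big)-\int\rho\,\pp_iw_k\,\nabla w_k\cdot\nabla\varphi=o(1).
\]
For $\theta$ the left side vanishes. Subtracting, we find $\frac1na_j\nabla\rho(y_j)=0$, so $y_j=0$. The defect measure is therefore $b\,\delta_0$ for some $b\ge0$.

To see that $b$ does not depend on the sequence, write
\[
\mathcal E=\int\big(\tfrac12vg-G\big)\rho-\tfrac12(v,v_s).
\]
The function $\frac12vg-G$ equals $\frac1nw^{p+1}+O(1+w^p)$ on $B_{R_1}$, and it is $O(v^2)$ outside. Hence $\lim\mathcal E$ is the sum of $b/n$ and a number depending only on $\theta$ and $V_*$.

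\emph{Step 4. Pointwise convergence.} Let $\mathcal K$ be compact, with $0\notin\mathcal K$ if $b>0$. The quantity $\int_{\mathcal K}|w-\theta|^{p+1}$ tends to zero along good sequences, and it is $O(1+D)$. So its integral over $[s-1,s]$ tends to zero. Lemma \ref{lem-eps}, with $r$ a small multiple of $\sqrt t$, shows that $w$ is locally bounded away from the origin, and everywhere if $b=0$. Parabolic regularity and \eqref{far} give the stated convergence, and (I) if $b=0$.

For \eqref{lower}, rescale the time $t$ to $1$. The rescaled solution is a nonnegative supersolution of the heat equation in $B_r\times[\frac12,1]$. On the lateral boundary it is at least $\theta(0)-O(r)-o(1)$. At time $1$ it is therefore at least $\theta(0)-O(r)-o(1)$ in $B_r$, and $r$ is arbitrary.

Finally, suppose that $w(\cdot,s_k)$ is bounded for some $s_k\to\infty$. By comparison with the ODE, $w$ stays bounded on intervals $[s_k,s_k+c]$. These contain a good sequence, so $b=0$.
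\end{proof}

\emph{In Sections \ref{sec-low}--\ref{sec-moment} we assume that $b>0$.}

\section{Excluding concentration for $n=3,4$}\label{sec-low}

\begin{proposition}\label{prop-low}
If $b>0$, then $n\ge5$.
\end{proposition}

\begin{proof}
Let $n\le4$ and $T_k\to\infty$. Consider $u_k=T_k^{m/2}u(\sqrt{T_k}x,T_kt)$ on $B_1\times[1,2]$. These functions are bounded below by a positive constant and bounded in $L^{p+1}$. They converge smoothly to $\Theta$ away from $x=0$. We drop the index $k$, and call an expression $F$ in $u$ and its derivatives \emph{negligible} if
\[
\lim_{r\to0}\limsup_{k\to\infty}\Big|\iint F\,\eta(x/r)\varphi(t)\,dx\,dt\Big|=0\qquad\mbox{for all }\varphi\in C_c^\infty(1,2).
\]
Every spatial divergence is negligible, because $\nabla\eta(x/r)$ is supported where the convergence is smooth. The time derivative of a negligible expression is negligible. So are $u^q$ for $q<p+1$, by H\"older's inequality, and $u_t^2$, by \eqref{diss}. So is
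\[
\tfrac12u^{-1/2}|\nabla u|^2=\dv(u^{1/2}\nabla u)-\tfrac23\pp_tu^{3/2}+u^{p+1/2}.
\]

Put $\sigma=u^{-1/m}$, so that $\sigma\lesssim u^{-1/2}\lesssim1$. We have
\[
\sigma^{-n}=u^{p+1},\qquad m^2\sigma^{-n}|\nabla\sigma|^2=|\nabla u|^2,\qquad m^2\sigma^{-n}\sigma_t^2=u_t^2 .
\]
Hence $\sigma^{1-n}$, $\sigma^{1-n}|\nabla\sigma|^2$ and $\sigma^{1-n}\sigma_t^2$ are negligible. Let $E$ be the trace-free part of $\nabla^2\sigma$. The equation for $u$ gives
\[
\Delta\sigma=\sigma_t+P,\qquad P:=\frac{\frac n2|\nabla\sigma|^2+\frac1m}\sigma,\qquad\sigma\nabla P=nE\nabla\sigma+\sigma_t\nabla\sigma .
\]
Set $J_1=\sigma^{-n}\sigma_t|\nabla\sigma|^2$ and $J_2=\sigma^{1-n}\nabla\sigma_t\cdot\nabla\sigma$. Using $\dv E=\frac{n-1}n\nabla\Delta\sigma$, we compute
\begin{align*}
\pp_t\big(\tfrac12\sigma^{1-n}|\nabla\sigma|^2\big)&=J_2-\tfrac{n-1}2J_1,\\
\dv(\sigma^{1-n}\sigma_t\nabla\sigma)&=J_2-\tfrac{n-2}2J_1+\sigma^{1-n}\sigma_t^2+\tfrac1m\sigma^{-n}\sigma_t,\\
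\dv(\sigma^{1-n}E\nabla\sigma)&=\sigma^{1-n}|E|^2+\tfrac{n-1}n(J_1+J_2).
\end{align*}
By the first two lines, $J_1$ and $J_2$ are negligible. By the third, so is $\sigma^{1-n}|E|^2$, and hence $\sigma^{2-n}|E|^2$.

Next let $P_1=\sigma^{-1}\big(\frac{4-n}2|\nabla\sigma|^2+\frac1m\big)$. Then
\begin{align*}
\dv(\sigma^{2-n}E\nabla\sigma)&=\sigma^{2-n}|E|^2+\tfrac{n-2}n\sigma J_1+\tfrac1n\sigma^{2-n}\nabla\big(P+(n-1)\sigma_t\big)\cdot\nabla\sigma,\\
\dv(\sigma^{2-n}\nabla\sigma)&=\sigma^{2-n}(P_1+\sigma_t).
\end{align*}
So $\sigma^{2-n}(P+(n-1)\sigma_t)(P_1+\sigma_t)-(n-2)\sigma J_1$ is negligible. We expand it and discard the negligible terms $\sigma^{2-n}\sigma_t^2$ and $\sigma^{1-n}\sigma_t$. What remains is
\[
\sigma^{2-n}PP_1+\tfrac{n(4-n)}2\sigma J_1\ge\tfrac1{m^2}\sigma^{-n}+\tfrac{n(4-n)}4\sigma^{-n}\big(|\nabla\sigma|^4+2\sigma\sigma_t|\nabla\sigma|^2\big)\ge\tfrac1{m^2}u^{p+1}-\sigma^{2-n}\sigma_t^2 .
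\]
Thus $u^{p+1}$ is negligible. On the other hand, $D\to0$ in measure on $[\ln T_k,\ln2T_k]$. By Proposition \ref{prop-outer}, $\liminf_k\iint u^{p+1}\eta(x/r)\varphi\ge b\int\varphi$ for every $r$ and every $\varphi\ge0$. This contradicts $b>0$.
\end{proof}

\section{The concentration scales $\mu$ and $\lambda$}

From now on $n\ge5$. Let $\xi(t)$ be a maximum point of $u(\cdot,t)$, and define the continuous function $\mu$ by
\[
\|u(\cdot,t)\|_{L^\infty}=\alpha_n\mu(t)^{-m}.
\]
By Proposition \ref{prop-outer}, $\mu+|\xi|=o(\sqrt t)$.

\begin{lemma}\label{lem-top}
Let $t_k\to\infty$, $|x_k|=o(\sqrt{t_k})$ and $\mu_k=\mu(t_k)$. Then a subsequence of $\mu_k^mu(x_k+\mu_k\,\cdot\,,t_k)$ converges in $C^2_{\rm loc}$ to zero or to a bubble. If $x_k=\xi(t_k)$, the limit is $U$.
\end{lemma}

\begin{proof}
Call $t$ regular if $\mu>\mu(t)/2$ on $[t-\mu(t)^2,t]$. Suppose first that the $t_k$ are regular, and rescale by $\mu_k$ about $(x_k,t_k)$. The rescaled solutions are bounded on $\R^n\times[-1,0]$. Their time derivatives solve a heat equation with bounded potential, and tend to zero in $L^2_{\rm loc}$ by \eqref{diss}. So they tend to zero locally uniformly, and the conclusion follows from \cite{CGS}.

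It remains to show that all large times are regular. Let the $t_k$ be regular, and suppose that $\mu/\mu_k$ first reaches $\frac12$ or $2$ at a time $\tilde t_k\in(t_k,t_k+4\mu_k^2]$. The argument above applies up to time $\tilde t_k$, with $x_k=\xi(t_k)$ and with $x_k=\xi(\tilde t_k)$. It gives $\mu(\tilde t_k)/\mu_k\to1$, a contradiction. Thus $\mu<2\mu(t')$ on $[t',t'+4\mu(t')^2]$ for every large regular $t'$.

If a large $t$ is not regular, there is $t'\in[t-\mu(t)^2,t)$ with $\mu(t')=\mu(t)/2$. By what we just proved, $t'$ is not regular either. Iterating, we find times in $[t-2\mu(t)^2,t]$ along which $\mu\to0$. This is impossible.
\end{proof}

Fix $\eps_0>0$ such that $2\eps_0\le\alpha_n2^{-m}$ and $2\eps_0\le|y|^m\theta(y)$ for $|y|\ge1$. Then fix $\delta\in(0,\frac12)$ such that $|y|^m\theta(y)\le\eps_0/2$ for $|y|\le2\delta$. With $t_*$ large, we define, in the spirit of \cite{Waldron,MTZ},
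\[
\lambda(t)=\max\big\{|x|:\ t_*\le\tau\le t,\ |x|\le2\delta\sqrt\tau,\ |x|^mu(x,\tau)\ge\eps_0\big\}.
\]
This function is nondecreasing, and $\lambda=o(\sqrt t)$ by Proposition \ref{prop-outer}. Evaluating $u$ at a point of $\pp B_\kappa(\zeta)$ farthest from the origin, we see that
\begin{equation}\label{inside}
\kappa+|\zeta|\le2\delta\sqrt t\ \mbox{ and }\ u(\cdot,t)\ge\tfrac12U_{\kappa,\zeta}\mbox{ on }B_\kappa(\zeta)\quad\Longrightarrow\quad\kappa+|\zeta|\le\lambda(t).
\end{equation}
In particular $\mu+|\xi|\le\lambda$.

\begin{lemma}\label{lem-barrier}
Fix $K\ge1$, $h\in(0,\frac12]$ and $\eps,C_0>0$. Let $\nu\to0$, and let $z=z_\nu$ satisfy
\[
|z|\le C_0(\nu^m|x|^{2-n}+1),\qquad|z_t-\Delta z|\le C_0(\nu^{m+2}|x|^{-n-2}+1)\qquad\mbox{on }\{|x|\ge K\nu\}\times[1-h,1].
\]
Assume that $|z|\le\eps\nu^m|x|^{2-n}$ for $|x|=K\nu$, and that $z\to0$ uniformly on $\{|x|\ge r\}$ for each $r>0$. Then
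\[
|z(x,1)|\le2(\eps+C_0K^{-2})\nu^m|x|^{2-n}+o(1)\qquad\mbox{for }|x|\ge K\nu .
\]
\end{lemma}

\begin{proof}
Let $\psi_t-\Delta\psi=C_0$ in $B_r$, with $\psi=C_0$ at $t=1-h$ and $\psi=0$ on $\pp B_r$. Since $\Delta|x|^{1-n}=(n-1)|x|^{-n-1}$, the maximum principle on $\{K\nu\le|x|\le r\}$ gives
\[
|z|\le(\eps+C_0K^{-2})\nu^m|x|^{2-n}\Big(2-\frac{K\nu}{|x|}\Big)+C_0\nu^me^{(t-1+h)\Delta}|x|^{2-n}+\psi+o(1).
\]
At $t=1$ the second term is $o(1)$, and $\sup\psi(\cdot,1)\to0$ as $r\to0$.
\end{proof}

\begin{lemma}\label{lem-neck}
For $2\lambda(t)\le|x|\le\sqrt t$,
\begin{equation}\label{neck}
|u-\Theta|+|x||\nabla(u-\Theta)|\le C\lambda(t)^m|x|^{2-n}+o(t^{-m/2}).
\end{equation}
\end{lemma}

\begin{proof}
Fix $t$, and put $\lambda=\lambda(t)$ and $t_0=(1-\delta^2)t$. On the set $\{\lambda\le|x|\le\delta\sqrt t\}\times[t_0,t]$ we have $u\le\eps_0|x|^{-m}$. By convexity,
\[
\tfrac12U_{\lambda,0}(x)+\tfrac12\Theta(x,\tau-t_0)
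\]
is a supersolution of \eqref{heat}. By the choice of $\eps_0$, it is at least $\eps_0|x|^{-m}$ on the parabolic boundary of this set. Together with Proposition \ref{prop-outer}, this gives
\[
u(x,t)\lesssim\lambda^m|x|^{2-n}+t^{-m/2}\qquad\mbox{for }|x|\ge\lambda .
\]
Now rescale $t$ to $1$ and apply Lemma \ref{lem-barrier} to $u-\Theta$, with $K=1$ and $\nu=\lambda/\sqrt t$. This bounds $|u-\Theta|$ for $|x|\ge\lambda$. On $Q_{|x|/2}(x,t)$ the function $u-\Theta$ solves a heat equation with potential $O(|x|^{-2})$, so the gradient bound follows.
\end{proof}

\section{Orthogonal conditions and the growth of $\mu$}

The next proposition is one half of the formal law. It holds whatever other bubbles are present.

\begin{proposition}\label{prop-inner}
Let $t_k'\le t_k$ and $t_k'\to\infty$, and write $\mu_k=\mu(t_k)$, $\lambda_k=\lambda(t_k)$. Assume that $\lambda_k=o(\sqrt{t_k'})$ and that $\mu\ge c_0\mu_k$ on $[t_k',t_k]$, with $c_0>0$ fixed. Then
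\begin{equation}\label{growth}
(\theta(0)-o(1))\,\mu_k^{m-2}\int_{t_k'}^{t_k}t^{-m/2}dt\le k_n\int_{\mu(t_k')/\mu_k}^1\tau^{1-m}d\tau+o(1).
\end{equation}
If in addition $n=6$, $t_k'=t_k/2$ and $\mu_k=o(\lambda_k)$, then for each fixed $K$,
\begin{equation}\label{mass}
\int_{t_k/2}^{t_k}\int_{B_{K\lambda_k}}u^2=o(t_k\lambda_k^2).
\end{equation}
\end{proposition}

\begin{proof}
We move $(\xi(t_k),t_k)$ to the origin and rescale by $\mu_k$, keeping the letter $u$. The time interval becomes $[-T,0]$, and $u\lesssim1$ on it. The radius $\lambda_k$ becomes $\hat\lambda\ge1$. Let $R(t)$ be the image of the radius $\lambda_k^{1/4}t^{3/8}$. From $\mu_k\le\lambda_k=o(\sqrt{t_k'})$ and \eqref{diss}, we obtain
\begin{equation}\label{R}
\max\big(\hat\lambda/R+R\dot R\big)\to0,\qquad\int_{-T}^0R^{-3}dt\to0,\qquad\mathcal D:=\int_{-T}^0\int_{B_R}u_t^2\to0 .
\end{equation}
All $o(1)$ terms below are uniform in time.

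\emph{Step 1. Modulation.} Write $W=U_{\kappa(t),\zeta(t)}$, $z=x-\zeta$ and $\phi=u-W$, and impose
\begin{equation}\label{orth}
\int\phi\,\eta(z)\,\pp_\kappa W=0,\qquad\int\phi\,\eta(z)\,\nabla W=0 .
\end{equation}
By Lemma \ref{lem-top} and the implicit function theorem, this is solvable at $t=0$ with $(\kappa,\zeta)=(1,0)+o(1)$. Fix a small $\eps_1>0$. We continue the solution backward to the largest interval $[-T_1,0]\subset[-T,0]$ on which
\[
\kappa\le2,\qquad|\zeta|\le3\hat\lambda,\qquad\|\phi\|_{L^\infty(B_2(\zeta))}\le\eps_1 .
\]
On this interval $\kappa\ge c_0/2$, and $|\zeta|\le2\hat\lambda$ by \eqref{inside}. A bubble that is $\eps_1$-close to $W$ on $B_2(\zeta)$, and whose difference with $W$ satisfies \eqref{orth}, equals $W$. So Lemma \ref{lem-top} shows that $\phi\to0$ locally uniformly in $z$. Hence either $T_1=T$ or $\kappa(-T_1)=2$.

Differentiating \eqref{orth} gives $|\dot\kappa|+|\dot\zeta|\lesssim\|u_t\|_{L^2(B_2(\zeta))}$. In particular $|\zeta(t)|\le o(1)+C\sqrt{\mathcal D|t|}$. Choose $M=M_k\to\infty$ so slowly that
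\[
M\le\min R,\qquad M(\mathcal D+\lambda_k^2/t_k)\to0,\qquad M^2\|\phi(\cdot,0)\|_{L^\infty(B_M)}\to0 .
\]
Define
\[
\ell(t)=\min\big\{R(t),(M^2+M^{-1/2}|t|)^{1/2}\big\},\qquad F(t)=\|u_t\|_{L^2(B_\ell)}+\ell^{-3/2}.
\]
By \eqref{R},
\begin{equation}\label{ell}
\ell\ge\ell(0)=M,\qquad|\ell\dot\ell|+|\zeta|/\ell\to0,\qquad|\dot\kappa|+|\dot\zeta|\lesssim F,\qquad\int_{-T_1}^0F^2dt\to0 .
\end{equation}

\emph{Step 2. A test function.} The equation reads
\[
u_t=L\phi+N,\qquad L=\Delta+pW^{p-1},\qquad N=u^p-W^p-pW^{p-1}\phi\ge0 .
\]
The kernel of $L$ contains
\[
\Psi=c_n\frac{|z|^2-\kappa^2}{(\kappa^2+|z|^2)^{n/2}}=\frac{c_n}{m\alpha_n}\kappa^{1-m}\pp_\kappa W,\qquad Y=c_n\nabla(\kappa^2+|z|^2)^{-m}.
\]
Let $\Gamma_1=c_n(|x|^{2-n}-\frac n2+m|x|^2)\1_{B_1}$. It is positive in $B_1$. Away from the origin it is $C^{1,1}$ and satisfies $\Delta\Gamma_1=|B_1|^{-1}\1_{B_1}$. Put
\[
\psi=\Gamma_1-c_n|x|^{2-n}\eta(4x)\in C^{1,1}(\R^n),\qquad\tilde\eta=\eta(4x/\ell),\qquad\Xi=\tilde\eta\,\Psi+\ell^{2-n}\psi(x/\ell).
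\]
Since $|\zeta|=o(\ell)$, the function $\ell^{n-2}\Xi(\ell\,\cdot)$ tends to $\Gamma_1$ away from the origin, and it equals $\Gamma_1$ outside $B_{1/2}$. Where $|x|$ is a small multiple of $\ell$ or less and $|z|\ge4$, the term $\Psi\sim|z|^{2-n}$ dominates. Therefore
\[
\Xi\ge0\ \mbox{ on }\{|z|\ge4\},\qquad\Xi\sim|z|^{2-n}\ \mbox{ on }\{|z|\ge4\}\cap B_{3\ell/4}.
\]
Also, $\Xi$ vanishes outside $B_\ell$, and in $B_\ell$
\begin{equation}\label{LXi}
L\Xi=\frac{1+o(1)}{|B_\ell|}+O(\ell^{2-n}\jb z^{-4}),\qquad\pp_t\Xi=\tilde\eta\,\pp_t\Psi+o(\ell^{-n}).
\end{equation}
The total field acting on the bubble is the nonnegative quantity
\[
H(t)=\frac1{|B_\ell|}\int_{B_\ell}u+\int_{|z|\ge4}N\,\Xi .
\]

\emph{Step 3. The remainder is controlled by $H$ and $F$.} For $r\ge1$ let $a(r)=r^{-n}\int_{B_r(\zeta)\cap B_\ell}|\phi|$. We claim that
\begin{equation}\label{avg}
a(r)\lesssim\min\{r^{-3/2},\ H+Fr^{-1/2}\}.
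\end{equation}
The first bound follows from \eqref{morrey} and $m\ge\frac32$. The mean of $W$ on $B_\ell$ is $O(\ell^{2-n})=O(\ell^{-3})$, so the second bound holds for $r\ge\ell/16$.

For $r\le\ell/16$, we represent $\tilde\eta\phi$ as the Newtonian potential of $-\Delta(\tilde\eta\phi)$ and use $-\Delta\phi=pW^{p-1}\phi+N-u_t$. This gives
\[
a(r)\lesssim a(2\ell)+\int_{B_{\ell/2}}\frac{\jb z^{-4}|\phi|+N+|u_t|}{(r+|z|)^{n-2}}\,dx .
\]
We have $N\lesssim|\phi|$ for $|z|\le4$. With $a^*=\sup_{r\ge1}a(r)$, the Cauchy--Schwarz inequality and $n\ge5$ now yield
\begin{equation}\label{astar}
a(r)\lesssim H+Fr^{-1/2}+a^*r^{-2}.
\end{equation}

Suppose that $(H+F)/a^*\to0$ along a sequence of indices $k$ and of times. The functions $\phi(\zeta+\cdot)/a^*$ are bounded in $L^1_{\rm loc}$, and hence in $H^2_{\rm loc}$ by the equation. Since $N=o(|\phi|)$ locally, a subsequence converges to a solution of $L\phi_\infty=0$. By \eqref{astar}, $\phi_\infty\ne0$ and $\phi_\infty=O(\jb z^{-2})$. By the nondegeneracy of the bubble, $\phi_\infty$ is a combination of $\pp_\kappa W$ and $\nabla W$. This contradicts \eqref{orth}. So $a^*\lesssim H+F$, and \eqref{avg} is proved.

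We write $\Err$ for any quantity that, for each $\eps>0$, is bounded by $\eps H+C_\eps F^2$ when $k$ is large. Let
\[
S_1=\int_{B_\ell}|\phi|\jb z^{1-n}\lesssim\int_1^\infty a\,dr,\qquad S_2=\int_{B_\ell}|\phi|\jb z^{-n}\lesssim\int_1^\infty a\,\frac{dr}r .
\]
By \eqref{avg} and dominated convergence, $S_1=o(1)$. Also $S_1\lesssim\min\{1,H^{1/3}\}+F^{1/2}$ and $S_2\lesssim H^{1/2}+F$. The norm $\|\phi\|_{L^2(B_4(\zeta))}$ is both $o(1)$ and $O(H+F)$, and $N\lesssim\phi^2$ on $B_4(\zeta)$. Consequently
\begin{equation}\label{err}
F(S_1^2+S_2)=\Err,\qquad\int_{|z|\le4}N=\Err,\qquad\ell^{2-n}\int_{B_\ell}|\phi|\jb z^{-4}\lesssim\ell^{-2}(H+F)=\Err .
\end{equation}

\emph{Step 4. The law for $\kappa$.} By \eqref{LXi} and \eqref{err},
\[
\int u_t\,\Xi=\int\phi\,L\Xi+\int N\,\Xi=H+\Err .
\]
Let $\mathcal M=\int u\,\Xi-\int W\Psi$, which is finite because $n\ge5$. Since $\int W_t\Psi=k_n\kappa^{1-m}\dot\kappa$, we get
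\[
\dot{\mathcal M}+k_n\kappa^{1-m}\dot\kappa=H+\int\phi\,\tilde\eta\,\pp_t\Psi-\int(1-\tilde\eta)W\pp_t\Psi+\Err .
\]
The last integral is $O(F\ell^{3-n})=O(F^2)$. Moreover $\pp_t\Psi=-\dot\zeta\cdot Y+O(F\jb z^{-n})$. With $\Pi=\int\phi\,\tilde\eta\,Y$, we have $|\Pi|\lesssim S_1$ and
\begin{equation}\label{law}
\dot{\mathcal M}+k_n\kappa^{1-m}\dot\kappa=H-\dot\zeta\cdot\Pi+\Err .
\end{equation}

The term $\dot\zeta\cdot\Pi$ is a time derivative up to $\Err$. To see this, note that $|L(\tilde\eta Y)|\lesssim\ell^{-n-1}$, and that $|\tilde\eta Y|\lesssim\Xi$ for $|z|\ge4$. With $c'=\frac{c_n}{n\alpha_n}\int|\nabla U|^2$, it follows that
\begin{gather*}
\int u_t\,\tilde\eta Y=O(H+F^2),\qquad-\int W_t\,\tilde\eta Y=c'\kappa^{-m}\dot\zeta+O(F\ell^{3-n}),\\
\int\phi\,\pp_t(\tilde\eta Y)=O(FS_2+H+F^2).
\end{gather*}
Hence $\dot\Pi=c'\kappa^{-m}\dot\zeta+O(H+F^2)$. Since $\Pi=o(1)$ and $F|\Pi|^2=\Err$,
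\[
\dot\zeta\cdot\Pi=\frac d{dt}\Big(\frac{\kappa^m|\Pi|^2}{2c'}\Big)+\Err .
\]

We now integrate \eqref{law} over $[-T_1,0]$. At the final time,
\[
|\mathcal M(0)|\lesssim M^2\|\phi(\cdot,0)\|_{L^\infty(B_M)}+M^{4-n}=o(1).
\]
At the initial time $\mathcal M$ may be large, but it has the right sign. Indeed $u\,\Xi\ge0$ for $|z|\ge4$, and $u\,\Xi-W\Psi\to0$ locally uniformly in $z$. So $\mathcal M(-T_1)\ge-o(1)$. Using \eqref{ell}, we conclude that
\begin{equation}\label{intH}
(1-o(1))\int_{-T_1}^0H\,dt\le k_n\int_{\kappa(-T_1)}^1\tau^{1-m}d\tau+o(1).
\end{equation}
Thus $\kappa(-T_1)\le1+o(1)$, so $T_1=T$. We have $\mu(t_k')/\mu_k\le\kappa(-T)+o(1)$ by the definition of $\mu$. Bounding the first term of $H$ from below by \eqref{lower} gives \eqref{growth}.

\emph{Step 5. Proof of \eqref{mass}.} For $n=6$ we have $N=\phi^2$, and $\int H\,dt\lesssim1$ by \eqref{intH}. We return to the original variables and fix $\eps>0$. For $t\le(1-\eps)t_k$, the radius $\ell$ is much larger than $\lambda_k$, by the choice of $M$. Hence $\Xi\gtrsim(K\lambda_k)^{-4}$ on $B_{K\lambda_k}\setminus B_{4\mu_k}(\zeta)$. The integral of $W^2$ over $\R^6$ and that of $u^2$ over $B_{4\mu_k}(\zeta)$ are $O(\mu_k^2)$. Therefore
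\[
\int_{t_k/2}^{(1-\eps)t_k}\int_{B_{K\lambda_k}}u^2\lesssim K^4\lambda_k^4+t_k\mu_k^2=o(t_k\lambda_k^2).
\]
By \eqref{morrey}, the remaining times contribute $O(\eps K^2t_k\lambda_k^2)$.
\end{proof}

We can apply \eqref{growth} with $c_0=1$ and with $t_k$ a minimum point of $\mu$ on $[t',t'']$. This gives
\begin{equation}\label{mono}
\mu(t')\le(1+o(1))\,\mu(t'')\qquad\mbox{whenever }t'\le t'',\quad t'\to\infty,\quad\lambda(t'')=o(\sqrt{t'}).
\end{equation}

\section{The second moment and the growth of $\lambda$}\label{sec-moment}

Let $\eta_R=\eta(x/R)$ and $\Omega_R=B_{2R}\setminus B_R$. Following \cite{MTZ}, we set
\[
I_R(t)=\int\eta_R\big(|x|^2e(u)-mu^2\big)dx .
\]
We write $I(t)$ for $I_R(t)$ with $R=(\lambda(t)\sqrt t)^{1/2}$, and put $I^*(t)=\sup_{[t_*,t]}I$. By \eqref{neck},
\begin{equation}\label{change}
|I_{R_2}(t)-I_{R_1}(t)|\lesssim\lambda(t)^{2m}R_1^{2-2m}+t^{-m}R_2^n\qquad\mbox{for }2\lambda(t)\le R_1\le R_2\le\sqrt t/2 .
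\end{equation}
The Pohozaev identity $u_t(x\cdot\nabla u+mu)=\dv\big[(x\cdot\nabla u+mu)\nabla u-x\,e(u)\big]$ gives
\[
\dot I_R=-\int|x|^2\eta_Ru_t^2-\int|x|^2u_t\nabla u\cdot\nabla\eta_R+2\int\nabla\eta_R\cdot\big[(x\cdot\nabla u+mu)\nabla u-x\,e(u)\big].
\]
Since $|\nabla\eta|^2\lesssim\eta$, this implies
\begin{equation}\label{virial}
\dot I_R\le2m\int u\,\nabla u\cdot\nabla\eta_R+C\int_{\Omega_R}(|\nabla u|^2+u^{p+1}).
\end{equation}
Testing the equation with $\eta_R|x|^2u$ gives
\begin{equation}\label{positive}
I_R=\int\eta_R\Big(u^2+\frac{|x|^2}nu^{p+1}-\frac{|x|^2}2uu_t\Big)+O\Big(\int_{\Omega_R}u^2\Big).
\end{equation}

\begin{proposition}\label{prop-moment}
Let $t/2\le t_1\le t_2\le t$, $\lambda=\lambda(t)$ and $\nu=\lambda/\sqrt t$.
\begin{itemize}
\item[(i)] $I(t_2)-I(t_1)\lesssim\lambda^2\big(\nu^{m-2}\,\frac{t_2-t_1}t+\nu^{m-1}\big)$.
\item[(ii)] If $n=6$, then for each fixed $K\ge2$, with $C$ independent of $K$,
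\[
I(t_2)-I(t_1)\le4\theta(0)\int_{t_1}^{t_2}\int_{B_{K\lambda}}u^2\,\frac{dx\,d\tau}\tau+(CK^{-2}+o(1))\lambda^2 .
\]
\item[(iii)] If $\lambda(t)\to\infty$, then $I^*(t)\sim\lambda(t)^2$.
\item[(iv)] If $\lambda\lesssim\mu$, then $I(t)=b_1\mu^2+b_2|\xi|^2+o(\mu^2)$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) Take $R=K(\lambda\sqrt t)^{1/2}$. By \eqref{change}, $|I-I_R|\lesssim K^n\lambda^2\nu^{m-1}$ on $[t/2,t]$. For $K=1$ we have $u+R|\nabla u|\lesssim t^{-m/2}$ on $\Omega_R$. So \eqref{virial} gives $\dot I_R\lesssim\nu^m=\lambda^2\nu^{m-2}/t$.

(ii) We keep $R=K(\lambda\sqrt t)^{1/2}$. By \eqref{neck}, on $\Omega_R$ at time $\tau$,
\[
|u-\theta(0)/\tau|+R|\nabla u|\le(CK^{-4}+o(1))/t .
\]
We also have $\int\nabla u\cdot\nabla\eta_R=\int\eta_R(u^2-u_t)$. Hence \eqref{virial} becomes
\[
\dot I_R\le\frac{4\theta(0)}\tau\Big(\int\eta_Ru^2-\frac d{d\tau}\int\eta_Ru\Big)+(CK^{-4}+o(1))\frac{\lambda^2}t .
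\]
By \eqref{neck}, the integral of $u^2$ over $B_{2R}\setminus B_{K\lambda}$ is at most $(CK^{-2}+o(1))\lambda^2$. With \eqref{morrey}, this gives $\int\eta_Ru\le C_KR^3\lambda=o(t\lambda^2)$. We integrate in $\tau$, and integrate the second term by parts.

(iii) There is $t_1\in[t/2,t]$ with $X(\ln t_1)\lesssim1$. Then $I_{2\lambda}(t_1)\lesssim\lambda^2$. By \eqref{change} and (i), $I(t)\lesssim\lambda(t)^2$. This proves the upper bound.

For the lower bound, let $(x_0,t_0)$ attain the maximum in the definition of $\lambda=\lambda(t)$. Then $|x_0|=\lambda=\lambda(t_0)$ and $t_0\to\infty$. By Lemma \ref{lem-eps},
\[
\iint_{Q_{\lambda/2}(x_0,t_0)}|x|^2u^{p+1}\gtrsim\lambda^4 .
\]
We average \eqref{positive}, with $R=K\lambda$, over $[t_0-\lambda^2,t_0]$. By \eqref{morrey} and \eqref{diss}, the term containing $uu_t$ contributes $o(\lambda^2)$. By \eqref{neck} and \eqref{change}, the last term in \eqref{positive} and the difference $I-I_{K\lambda}$ are bounded by $(CK^{2-2m}+o(1))\lambda^2$. For $K$ large, the average of $I$ is therefore at least $c\lambda^2$.

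(iv) This follows from Lemma \ref{lem-top} and \eqref{change}, because
\[
\int\big(|x|^2e(U_{\mu,\xi})-mU_{\mu,\xi}^2\big)=b_1\mu^2+b_2|\xi|^2 .\qedhere
\]
\end{proof}

\section{Properties of the solution $u$}\label{sec-final}

\begin{proof}[Proof of Theorem \ref{main}]
By Propositions \ref{prop-outer} and \ref{prop-low}, we may assume that $b>0$ and $n\ge5$.

\smallskip
\emph{The case $n=5$.} By \eqref{growth}, there is $C_1$ with the following property. If $t$ is large, $t/2\le t'\le t$ and $\mu\ge\mu(t)/2$ on $[t',t]$, then $t-t'\le C_1\mu(t)^{1/2}t^{3/4}$. This bound is $o(t)$. So for every large $t$ there is $t'<t$ with
\[
\mu(t')=\mu(t)/2,\qquad t-t'\le C_1\mu(t)^{1/2}t^{3/4}.
\]
We iterate. The time steps decrease geometrically, so we find times in $[t/2,t]$ along which $\mu\to0$. This is impossible, and so $b=0$ for $n=5$.

\smallskip
\emph{The case $n\ge7$.} Here $m>2$. Suppose that $\lambda\to\infty$. By Proposition \ref{prop-moment}(i) and (iii),
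\[
I^*(t)\le I^*(t/2)+C\nu(t)^{m-2}I^*(t).
\]
Since $\nu\to0$, this gives $\lambda=t^{o(1)}$. Then $\sum_j\nu(2^j)^{m-2}<\infty$, and the same inequality shows that $I^*$ is bounded. This is a contradiction, so $\lambda$ is bounded.

Now \eqref{mono} holds for all $t''\ge t'$. As $\mu\le\lambda$, the function $\mu$ has a finite positive limit. Summing (i) over dyadic intervals gives $I(t'')\le I(t')+o(1)$ for all $t''\ge t'$. By (iv), $I$ is bounded, so it converges. Hence $|\xi(t)|$ converges. Condition \eqref{data} is preserved by translations, so $|\xi(t)-x_0|$ converges for every $x_0$. Thus $\xi(t)$ converges.

\smallskip
\emph{The case $n=6$.} Put $\beta=\frac54\theta(0)$. We first show that
\begin{equation}\label{up}
\mu(t')\le\big((t'/t)^\beta+o(1)\big)\mu(t)\qquad\mbox{uniformly for }t/2\le t'\le t .
\end{equation}
Along a sequence with $\mu(t')/\mu(t)\to0$ there is nothing to prove. If this ratio stays above some $c>0$, then $\mu\ge c\mu(t)/2$ on $[t',t]$ by \eqref{mono}. In that case \eqref{up} follows from \eqref{growth} and $k_6=\frac45$. In particular $\mu\ge t^{\beta-o(1)}$. So $\lambda\to\infty$, and $\mu=o(\sqrt t)$ forces $\theta(0)\le\frac25$.

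Next we show that $\lambda\lesssim\mu$. By Proposition \ref{prop-moment}(i) and (iii), $I^*(t)\le2I^*((1-h)t)$ for a small fixed $h$. Hence $I^*(t)\lesssim I^*(t/2)$. Let
\[
\mathcal Y(t)=I^*(t)/\mu(t)^2\sim\lambda(t)^2/\mu(t)^2 .
\]
If $\mathcal Y$ is unbounded, there are $t_k\to\infty$ with $\mathcal Y(t_k)\to\infty$ and $\mathcal Y(t_k)>\mathcal Y(t_k/2)$. Then $\mu(t_k)=o(\lambda(t_k))$ and $\mu(t_k)\lesssim\mu(t_k/2)$. By \eqref{mono}, the hypotheses of \eqref{mass} hold. Proposition \ref{prop-moment}(ii) then gives $I^*(t_k)\le(1+o(1))I^*(t_k/2)$. Combining this with \eqref{up},
\[
\mathcal Y(t_k)\le(4^{-\beta}+o(1))\,\mathcal Y(t_k/2),
\]
a contradiction. So $\lambda\sim\mu$, and $\mu(\tau)\sim\mu(t)$ for $\tau\in[t/2,t]$.

By Lemma \ref{lem-top}, we now have $\int_{B_{K\lambda(t)}}u(\cdot,\tau)^2\le(\int U^2+o(1))\mu(\tau)^2$ for such $\tau$. We insert this in Proposition \ref{prop-moment}(ii), use (iv) and \eqref{six}, and let $K\to\infty$. With $c=b_2/b_1$, the result is
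\[
\mu(t)^2+c|\xi(t)|^2\le\mu(t')^2+c|\xi(t')|^2+2\beta\int_{t'}^t\mu^2\,\frac{d\tau}\tau+o(\mu(t)^2).
\]
We bound the integral by \eqref{up}, and obtain
\begin{equation}\label{down}
(t'/t)^{2\beta}\mu(t)^2+c|\xi(t)|^2\le\mu(t')^2+c|\xi(t')|^2+o(\mu(t)^2).
\end{equation}
By \eqref{up} again, $|\xi(t)|^2\le|\xi(t/2)|^2+o(\mu(t)^2)$. The ratio $|\xi|/\mu$ is bounded, and we get
\[
\limsup|\xi|^2/\mu^2\le4^{-\beta}\limsup|\xi|^2/\mu^2 .
\]
So $\xi=o(\mu)$. Now \eqref{up} and \eqref{down} give $\mu(t')/\mu(t)=(t'/t)^\beta+o(1)$, uniformly for $t/2\le t'\le t$. This proves \eqref{rate6}.

\smallskip
\emph{Proof of \eqref{resolution}.} For $n\ge6$ we have shown that $\lambda\sim\mu$ and that, for $(1-h)t\le\tau\le t$ with $h\le\frac12$,
\[
|\mu(\tau)-\mu(t)|+|\xi(\tau)-\xi(t)|\le(Ch+o(1))\mu(t).
\]
Fix $t$, and let $W=U_{\mu(t),\xi(t)}$, $\lambda=\lambda(t)$ and $z=u-\Theta-W$. Let $K\ge2$. By Lemma \ref{lem-top}, $z(\cdot,t)=o(W)$ on $B_{K\lambda}$, and $|z|\le(Ch+o(1))W$ on $\pp B_{K\lambda}\times[(1-h)t,t]$. Outside $B_{2\lambda}$ we have $W\sim\lambda^m|x|^{2-n}$. Lemmas \ref{lem-neck} and \ref{lem-barrier} therefore give
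\[
|z(x,t)|\le C(h+K^{-2})W+o(t^{-m/2})\qquad\mbox{for }K\lambda\le|x|\le\sqrt t .
\]
For $|x|\ge\sqrt t$ we have $W=o(\Theta)$ and $u=(1+o(1))\Theta$. Letting $h\to0$ and $K\to\infty$ proves \eqref{resolution}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{threshold}]
The minimal self-similar solution $\underline\Theta_A$ is the limit of the monotone iteration in Duhamel's formula with initial value $A|x|^{-m}$. So it lies below every nonnegative supersolution with that initial value.

Suppose that $u$ is subthreshold. Let $\tilde u$ be the global solution with initial value $(1+\eps)u_0$. Then $\tilde u\ge(1+\eps)u$, and Theorem \ref{main} applies to both solutions. If $u$ satisfied (II), we would have
\[
(1+\eps)\|U\|_{L^{p+1}(B_K)}-o(1)\le\|\tilde u(\cdot,t)\|_{L^{p+1}(B_{K\mu}(\xi))}\le\|U\|_{L^{p+1}(\R^n)}+o(1),
\]
which is false for large $K$. So $u$ satisfies (I), and the two profiles obey $\tilde\theta\ge(1+\eps)\theta$.

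Suppose that $\theta\ne\underline\theta_A$. The quotient $(\theta-\underline\theta_A)/(\tilde\theta-\theta)$ vanishes at infinity, so it has a positive maximum $\tau$. Then $f=\tau(\tilde\theta-\theta)-(\theta-\underline\theta_A)$ is nonnegative and vanishes at some point. By strict convexity, $\mathcal Lf>p\theta^{p-1}f$. This is impossible at a zero minimum of $f$. Hence $\theta=\underline\theta_A$.

Conversely, let (I) hold with $\theta=\underline\theta_A$. Take $A'\in(A,A^*)$. The function $(A/A')\underline\Theta_{A'}$ is a supersolution, so it lies above $\underline\Theta_A$. Hence $u(\cdot,t_1)\le c\,\underline\Theta_{A'}(\cdot,t_1)$ for some $t_1$ and some $c<1$. Let $\tilde u$ start from $(1+\eps)u_0$. By comparison, $\tilde u\le a(t)u$, where
\[
\dot a=(a^p-a)\|u(\cdot,t)\|_{L^\infty}^{p-1},\qquad a(0)=1+\eps .
\]
For small $\eps$ we have $a\le1/c$ on $[0,t_1]$. So $\tilde u\le\underline\Theta_{A'}$ for $t\ge t_1$, and $\tilde u$ is global.

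A threshold solution therefore satisfies (II), or (I) with a non-minimal profile. This gives (a). For (b) we use Lemma \ref{lem-profile}, with $A_c=\Lambda(\frac25)$. If $A\le A_c$, the set $\mathcal S_A$ has one element, which excludes (I). If $A>A_c$, every element has $\theta(0)>\frac25$, which excludes (II). For (c), the set $\mathcal S_A$ has one element when $A$ is small, by Lemma \ref{lem-profile} and the uniqueness theorem of \cite{Naito08} quoted in the introduction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Let $\alpha=2k/5$. Let $c^*<\infty$ be the supremum of those $c\ge0$ for which $\theta_\alpha+c\,\eta$ gives a global solution, and put $u_0=\theta_\alpha+c^*\eta$. By comparison, the solution starting from $au_0$ is global for $a<1$ and blows up for $a>1$. Since $u_0$ is radially nonincreasing, the solution starting from $u_0$ is global; see \cite{GV} and \cite[Table 1]{Q17}. Condition \eqref{data} holds by \eqref{tail} below. Theorem \ref{threshold}(b) gives the rate.
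\end{proof}

\appendix

\section{Proof of Lemma \ref{lem-V}}\label{app-V}

We extend $\omega$ by a large constant to $(0,1)$, so that the inequality in \eqref{data} holds for all $x\ne0$. We then replace $\omega$ by the larger function $\frac12\int_0^1\omega(r\tau)\tau^{-1/2}d\tau$. The new $\omega$ is nonincreasing and satisfies the Dini condition, and $r^{1/2}\omega(r)$ is nondecreasing. Thus $\omega(r')\le\omega(r)(1+(r/r')^{1/2})$ for all $r,r'>0$.

Let $d(x,t)=(|x|^2+t)^{1/2}$. For $0\le a<n$ and $0\le\tau\le t$, we have $e^{(t-\tau)\Delta}d(\cdot,\tau)^{-a}\lesssim d(\cdot,t)^{-a}$. If $a+\frac12<n$, the same bound holds for $\omega(d)d^{-a}$. On the support of $\chi(x/\sqrt t)$ we have $d^{-2}\le R_0^{-1}t^{-1/2}d^{-1}$. Since $m+\frac32<n$, both $f=d^{-m}$ and $f=\omega(d)d^{-m}$ satisfy
\begin{equation}\label{duh}
\int_0^te^{(t-\tau)\Delta}\big(\chi d^{-2}f\big)(\cdot,\tau)\,d\tau\le\frac C{R_0}\,\frac{\sqrt t}d\,f .
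\end{equation}
For large $R_0$, the Picard iteration for
\[
\mathcal V_t=\Delta\mathcal V+\chi(x/\sqrt t)\mathcal V^p
\]
therefore converges in the class $0\le\mathcal V\le Cd^{-m}$. We call the solution $\mathcal V$ for the initial value $u_0$, and $\mathcal V_*$ for the initial value $A|x|^{-m}$. Applying \eqref{duh} to the iterates gives $|\mathcal V-\mathcal V_*|\lesssim\omega(d)d^{-m}$.

The function $\mathcal V_*=t^{-m/2}V_*(x/\sqrt t)$ is self-similar. It satisfies $\mathcal V_*\ge Ae^{t\Delta}|x|^{-m}\gtrsim d^{-m}$, and $|y|^mV_*\to A$ by \eqref{duh}. Put $V=t^{m/2}\mathcal V$ and $\epsilon(s)=\omega(e^{s/2})$. We have
\[
V_s=t^{m/2}\big(t\pp_t+\tfrac12x\cdot\nabla+\tfrac m2\big)(\mathcal V-\mathcal V_*).
\]
The derivative bounds now follow from interior Schauder estimates on the cylinders $Q_{\sqrt t/2}(x,t)$.

All iterates lie below $u$, so $\mathcal V\le u$. On a bounded time interval, $u-\mathcal V$ solves a heat equation with zero initial value, a bounded potential, and a bounded source supported in $\{|x|\le2R_0\sqrt t\}$. Hence $u-\mathcal V=O(e^{-|x|^2/(5t)})$ there. Interior estimates give the bounds on the derivatives of $v$.\qed

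\section{Proof of Lemma \ref{lem-profile}}\label{app-profile}

\emph{Symmetry.} Let $\theta\in\mathcal S_A$, and let $\Sigma=\{x\cdot\mathbf e>c\}$ with $|\mathbf e|=1$ and $c>0$. Let $\Theta^c$ be the reflection of $\Theta$ in $\pp\Sigma$. On $\overline\Sigma\times[0,1]$ the function $\Theta$ is bounded and continuous, with initial value $A|x|^{-m}$. The initial value of $\Theta^c$ is larger there, and $\Theta^c\to\infty$ at its singular point. So $(\Theta-\Theta^c)_+$ vanishes on the parabolic boundary. It is a bounded subsolution of a heat equation with bounded potential, and hence it is zero. Letting $c\to0$ shows that $\theta$ is radial.

\smallskip
\emph{Countability.} The function $q=r^m\theta_\alpha$ solves
\[
(re^{r^2/4}q')'=r^{-1}e^{r^2/4}(m^2q-q^p).
\]
The quantity $\frac12r^2q'^2-\frac{m^2}2q^2+\frac1{p+1}q^{p+1}$ vanishes at $r=0$, and its derivative is $-\frac12r^3q'^2$. So $q$ is positive, is bounded by a constant depending only on $n$, and stays away from zero for $r\ge1$. For $r\ge R\ge1$, integrating the equation gives
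\begin{equation}\label{tail}
|q'(r)|\le e^{(R^2-r^2)/4}|q'(R)|+Cr^{-3},\qquad|q(r)-q(R)|\le2|q'(R)|+CR^{-2}.
\end{equation}
Hence $\Lambda(\alpha)$ exists and is positive. Letting $\alpha\to0$ and then $R\to\infty$ shows that $\Lambda(0+)=0$.

Fix $\alpha_0>0$ and a large $R$. For complex $\alpha$ near $\alpha_0$, the solution on $[0,R]$ is holomorphic in $\alpha$. The estimates \eqref{tail} remain valid as long as $|q-\Lambda(\alpha_0)|\le\Lambda(\alpha_0)/2$. They show that $q$ stays in this disc for $r\ge R$ and converges uniformly in $\alpha$. So $\Lambda$ is real analytic. It is not constant, and therefore its level sets are countable.

\smallskip
\emph{The case $n=6$.} We claim that $\mathcal S_A$ has only one element if its minimal element $\underline\theta$ satisfies $\underline\theta(0)\le\frac25$. Let $\theta\in\mathcal S_A$ and $z=\theta-\underline\theta\ge0$. Then
\[
z''+fz'+cz+z^2=0,\qquad f=\frac5r+\frac r2,\qquad c=1+2\underline\theta .
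\]
Here $c\le\frac95$ and $c'\le0$, because $(r^5e^{r^2/4}\underline\theta')'<0$.

Regard this as a linear equation with potential $c+z=1+O(r^{-2})$. For large $r$, the functions $r^{-2}+r^{-3}$ and $e^{-r^2/5}$ are positive strict supersolutions. Since $z=o(r^{-2})$, the maximum principle gives $z\le\eps(r^{-2}+r^{-3})+Ce^{-r^2/5}$ for every $\eps>0$. Hence $z,z'=O(e^{-r^2/6})$.

We use a generalized Pohozaev function of the kind studied in \cite{ShW}:
\[
J=r^6e^{3r^2/10}\Big[\frac12z'^2+\frac25fzz'+\frac12\Big(c-\frac35-\frac{r^2}{50}\Big)z^2+\frac13z^3\Big].
\]
When we differentiate, the terms in $z'^2$, $zz'$, $z^2z'$ and $z^3$ cancel, and we are left with
\[
J'=r^6e^{3r^2/10}\Big[\frac f5\Big(c-\frac95-\frac{3r^2}{50}\Big)+\frac{c'}2-\frac r{50}\Big]z^2 .
\]
The bracket is negative, and $J(0)=J(\infty)=0$. So $z=0$, which proves the claim.

If $\alpha\le\frac25$, the minimal element of $\mathcal S_{\Lambda(\alpha)}$ is at most $\frac25$ at the origin. By the claim, $\Lambda(\alpha')\ne\Lambda(\alpha)$ for every $\alpha'\ne\alpha$. Since $\Lambda$ is positive and continuous with $\Lambda(0+)=0$, it is increasing on $(0,\frac25]$ and larger than $\Lambda(\frac25)$ on $(\frac25,\infty)$.\qed

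\begin{thebibliography}{99}

\bibitem{Aryan} S.~Aryan. Continuous-in-time bubbling for the energy-critical heat flow. arXiv:2512.18840.

\bibitem{BV} M.-F. Bidaut-V\'eron. Initial blow-up for the solutions of a semilinear parabolic equation with source term. In \emph{\'Equations aux d\'eriv\'ees partielles et applications}, pages 189--198. Gauthier-Villars, Paris, 1998.

\bibitem{BK} H.~Brezis and T.~Kato. Remarks on the Schr\"odinger operator with singular complex potentials. \emph{J. Math. Pures Appl.}, 58:137--151, 1979.

\bibitem{CGS} L.~Caffarelli, B.~Gidas, and J.~Spruck. Asymptotic symmetry and local behavior of semilinear elliptic equations with critical Sobolev growth. \emph{Comm. Pure Appl. Math.}, 42:271--297, 1989.

\bibitem{CW} T.~Cazenave and F.~B. Weissler. Asymptotically self-similar global solutions of the nonlinear Schr\"odinger and heat equations. \emph{Math. Z.}, 228:83--120, 1998.

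\bibitem{CDZ} K.-S. Chou, S.-Z. Du, and G.-F. Zheng. On partial regularity of the borderline solution of semilinear parabolic problems. \emph{Calc. Var. Partial Differential Equations}, 30:251--275, 2007.

\bibitem{DMW} M.~del Pino, M.~Musso, and J.~Wei. Infinite-time blow-up for the 3-dimensional energy-critical heat equation. \emph{Anal. PDE}, 13:215--274, 2020.

\bibitem{EK} M.~Escobedo and O.~Kavian. Variational problems related to self-similar solutions of the heat equation. \emph{Nonlinear Anal.}, 11:1103--1133, 1987.

\bibitem{FK} M.~Fila and J.~R. King. Grow up and slow decay in the critical Sobolev case. \emph{Netw. Heterog. Media}, 7:661--671, 2012.

\bibitem{Fujita} H.~Fujita. On the blowing up of solutions of the Cauchy problem for $u_t=\Delta u+u^{1+\alpha}$. \emph{J. Fac. Sci. Univ. Tokyo Sect. I}, 13:109--124, 1966.

\bibitem{GV} V.~A. Galaktionov and J.~L. V\'azquez. Continuation of blowup solutions of nonlinear heat equations in several space dimensions. \emph{Comm. Pure Appl. Math.}, 50:1--67, 1997.

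\bibitem{GS} B.~Gidas and J.~Spruck. Global and local behavior of positive solutions of nonlinear elliptic equations. \emph{Comm. Pure Appl. Math.}, 34:525--598, 1981.

\bibitem{GK} Y.~Giga and R.~V. Kohn. Characterizing blowup using similarity variables. \emph{Indiana Univ. Math. J.}, 36:1--40, 1987.

\bibitem{HW} A.~Haraux and F.~B. Weissler. Non-uniqueness for a semilinear initial value problem. \emph{Indiana Univ. Math. J.}, 31:167--189, 1982.

\bibitem{HTZ} K.~Hisa, J.~Takahashi, and E.~Zhanpeisov. Infinite time blow-up and slow decay for the six dimensional energy-critical heat equation with self-similarly decaying initial data. arXiv:2604.20396.

\bibitem{JK} U.~Jeong and T.~Kim. Classification for the $2$-equivariant harmonic map heat flow and the radial energy-critical nonlinear heat equation in dimension $6$. arXiv:2609.27683.

\bibitem{KM1} K.~Kim and F.~Merle. On classification of global dynamics for energy-critical equivariant harmonic map heat flow and radial nonlinear heat equation. \emph{Comm. Pure Appl. Math.}, 2025.

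\bibitem{KM2} K.~Kim and F.~Merle. Rigidity results in multi-bubble dynamics for non-radial energy-critical heat equation. arXiv:2601.12517.

\bibitem{LeeNi} T.-Y. Lee and W.-M. Ni. Global existence, large time behavior and life span of solutions of a semilinear parabolic Cauchy problem. \emph{Trans. Amer. Math. Soc.}, 333:365--378, 1992.

\bibitem{Levine} H.~A. Levine. Some nonexistence and instability theorems for solutions of formally parabolic equations of the form $Pu_t=-Au+\mathcal F(u)$. \emph{Arch. Rational Mech. Anal.}, 51:371--386, 1973.

\bibitem{LWZZ} Z.~Li, J.~Wei, Q.~Zhang, and Y.~Zhou. Long-time dynamics for the energy critical heat equation in $\R^5$. arXiv:2308.09754.

\bibitem{Lions} P.-L. Lions. The concentration-compactness principle in the calculus of variations. The limit case, part 1. \emph{Rev. Mat. Iberoamericana}, 1(1):145--201, 1985.

\bibitem{MTZ} H.~Miura, J.~Takahashi, and Y.~Zhou. Type I blow-up and energy collapsing for the energy-critical nonlinear heat equation in higher dimensions. arXiv:2612.41244.

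\bibitem{Naito08} Y.~Naito. Self-similar solutions for a semilinear heat equation with critical Sobolev exponent. \emph{Indiana Univ. Math. J.}, 57:1283--1315, 2008.

\bibitem{Naito20} Y.~Naito. Asymptotically self-similar behaviour of global solutions for semilinear heat equations with algebraically decaying initial data. \emph{Proc. Roy. Soc. Edinburgh Sect. A}, 150:789--811, 2020.

\bibitem{Obata} M.~Obata. The conjectures on conformal transformations of Riemannian manifolds. \emph{J. Differential Geom.}, 6:247--258, 1971.

\bibitem{PQ} P.~Pol\'a\v cik and P.~Quittner. Asymptotic behavior of threshold and sub-threshold solutions of a semilinear heat equation. \emph{Asymptot. Anal.}, 57:125--141, 2008.

\bibitem{Q17} P.~Quittner. Threshold and strong threshold solutions of a semilinear parabolic equation. \emph{Adv. Differential Equations}, 22:433--456, 2017.

\bibitem{QS} P.~Quittner and Ph.~Souplet. \emph{Superlinear parabolic problems}. Second edition, Birkh\"auser/Springer, Cham, 2019.

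\bibitem{ShW} N.~Shioji and K.~Watanabe. A generalized Poho\v zaev identity and uniqueness of positive radial solutions of $\Delta u+g(r)u+h(r)u^p=0$. \emph{J. Differential Equations}, 255:4448--4475, 2013.

\bibitem{SW} Ph.~Souplet and F.~B. Weissler. Regular self-similar solutions of the nonlinear heat equation with initial data above the singular steady state. \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire}, 20:213--235, 2003.

\bibitem{Waldron} A.~Waldron. Long-time existence for Yang--Mills flow. \emph{Invent. Math.}, 217:1069--1147, 2019.

\bibitem{WW} K.~Wang and J.~Wei. Refined blowup analysis and nonexistence of Type II blowups for an energy critical nonlinear heat equation. arXiv:2101.07186.

\bibitem{WZZ} J.~Wei, Q.~Zhang, and Y.~Zhou. On Fila--King conjecture in dimension four. arXiv:2210.04352.

\end{thebibliography}
\end{document}
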